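\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand\RR{\mathbb{R}}
\newcommand\CI{C^\infty}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\WF{\operatorname{WF}}
\newcommand\WFe{\operatorname{WF}_{\mathrm e}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\Id{\mathrm{Id}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\sD{\mathsf{D}}
\newcommand\sH{\mathsf{H}}
\newcommand\bw{\mathbf{w}}
\newcommand\bh{\mathbf{h}}
\newcommand\bu{\mathbf{u}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
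\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Bulk-cone singularities for linearized gravity]{Bulk-cone singularities for the linearized Einstein equations on asymptotically anti-de Sitter spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how singularities of gravitational perturbations are reflected by, and recorded on, the conformal boundary of an asymptotically anti-de Sitter Einstein space. The dimension is arbitrary, at least four, and no symmetry is assumed. It follows that the retarded two-point function of the holographic stress tensor is singular at the end of every broken null geodesic through the bulk and, off the boundary light cone, nowhere else. This is the bulk-cone conjecture of Hubeny, Liu and Rangamani for linearized gravity. In contrast with the scalar fields treated earlier, the problem is non-scalar to leading order at the boundary; we overcome this by means of a singular trivialization.
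\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a $\CI$ manifold of dimension $n+1\geq4$ with boundary $Y$, and let $g$ be a Lorentz metric of signature $(-,+,\ldots,+)$ on its interior $X^\circ$, with $\Ric(g)=-ng$. We suppose that $g$ is asymptotically anti-de Sitter, meaning that in a collar neighborhood of $Y=\{x=0\}$, with coordinates $(x,y)$,
\begin{equation}\label{eq:g}
g=\frac{dx^2+k}{x^2},\qquad k=k_0+x^2k_2+x^3k_3.
\end{equation}
Here $k_0$ is a Lorentz metric on $Y$, $k_2$ is a smooth tensor on $Y$, and $k_3$ is an $x$-dependent tensor on $Y$ with components in $\cB$. The space $\cB$ consists of the functions which, with all their derivatives by $x\pa_x$ and $\pa_y$, are locally bounded up to $Y$. Every metric with a Fefferman-Graham expansion \cite{FG}, with or without logarithmic terms, has this form. We extend $x$ to a positive smooth function on $X^\circ$.

{\em Our standing causality assumption is that there are $t,\tau\in\CI(X)$ such that $dt$ and $d\tau$ are timelike for $x^2g$ and lie in the same half-cone, and all sets $\{t\geq t_0,\ \tau\leq\tau_0\}$ are compact.}

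If $X$ has a proper time function, as anti-de Sitter space does, one takes $\tau=t$. Outside a Schwarzschild-anti-de Sitter black hole one takes $\tau=t+r_*/2$, where $r_*$ is the tortoise distance from $Y$. A distribution is {\em forward} if it is supported in some $\{t\geq t_0\}$, and {\em backward} if it is supported in some $\{\tau\leq\tau_0\}$.

We identify vectors with covectors by $g$, and take components of tensors in the frame $e_0=x\pa_x$, $e_a=x\pa_{y_a}$, $1\leq a\leq n$. A distribution $u$ on $X^\circ$ belongs to $\cD^s$ if, near each point of $Y$, it is smooth in $x>0$ with values in distributions in $y$, and $x^{-s'}(x\pa_x)^ju$ is a bounded family of distributions for all $j$ and all $s'<s$. Put $\cD=\bigcup_s\cD^s$ and $\cD^+=\bigcup_{s>0}\cD^s$.

Let $\cE$ be twice the linearization of $\Ric(g)+ng$. A {\em solution} is a symmetric two-tensor $h$ with $\cE h=0$. The Lie derivatives $\cL_Vg$ are the pure gauge solutions. For a symmetric two-tensor $\gamma$ on $Y$, the condition $h-x^{-2}\gamma\in\cD^+$ near $Y$ says that $h$ perturbs the boundary metric by $\gamma$.

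\begin{prop}\label{prop:forward}
\begin{enumerate}
\item For each trace-free, compactly supported distribution $\gamma$ there is a forward solution $h$ with $h-x^{-2}\gamma\in\cD^+$ near $Y$. It is unique up to adding $\cL_Vg$ with $V\in\cD^+$ forward.
\item A solution which is in $\cD^+$ near a point of $Y$ can be put in de Donder gauge there by some $V\in\cD^+$. It then equals $x^{n-2}T$ modulo $\cD^{n+1}$, where $T=T(h)$ is a tensor on $Y$ which does not depend on $V$.
\end{enumerate}
\end{prop}

Up to a constant, $T(h)$ is the variation of the holographic stress tensor \cite{HSS}. For the solution in (1) it is defined on $Y\setminus\supp\gamma$, and we denote it by $T_\gamma$. Letting $\gamma$ run through the point sources at $y$, we obtain a matrix-valued distribution $G_y$ on $Y\setminus\{y\}$, the {\em retarded two-point function} of the stress tensor.

We next describe the relevant curves. Write covectors as $\xi\,dx+\eta\cdot dy$, so that the dual metric function of $x^2g$ is $\xi^2-r$, with $r=-k^{ab}\eta_a\eta_b$. Since $\pa_xr=0$ at $Y$, a null bicharacteristic tangent to $Y$ stays in $Y$. Since $r(|x|,y,\eta)$ is $C^2$, uniqueness for its Hamilton flow shows that reflections cannot accumulate.

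\begin{Def}
A {\em bulk ray} is a null bicharacteristic of $x^2g$ over $X^\circ$, continued by $\xi\mapsto-\xi$ whenever it reaches $Y$. Each {\em reflection point} is regarded as the timelike covector $(y,\eta)\in T^*Y$. A {\em boundary ray} is a null bicharacteristic of $k_0$ in $T^*Y\setminus o$. The points of a ray are ordered by $t$.
\end{Def}

Traced backward, a maximal ray leaves each set $\{t\geq t_0\}$, for otherwise it would stay in a compact set while $t$ decreases at a definite rate. Likewise, traced forward it leaves each set $\{\tau\leq\tau_0\}$.

A pure gauge solution can be singular anywhere, so such singularities have to be discarded.

\begin{Def}
A point $p\in T^*X^\circ\setminus o$ is {\em not} in the {\em essential wave front set} $\WFe(h)$ if $p\notin\WF(h-\cL_Vg)$ for some distribution $V$. A point $q\in T^*Y\setminus o$ is {\em not} in $\WFe(\gamma)$ if $q\notin\WF(\gamma-\cL_vk_0-\varphi k_0)$ for some distributions $v$ and $\varphi$ on $Y$.
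\end{Def}

We can now state the main results.

\begin{thm}[See \cite{V-AdS} for propagation of singularities for scalar fields]\label{thm:prop}
Let $h\in\cD^+$ be a solution, and let $\Gamma$ be a bulk ray. Then either all interior points of $\Gamma$ lie in $\WFe(h)$ and all its reflection points lie in $\WF(T(h))$, or no point of $\Gamma$ lies in either set.
\end{thm}

\begin{thm}\label{thm:cone}
Let $\gamma$ be as in Proposition~\ref{prop:forward}, and let $q'$ be a non-zero covector over $Y\setminus\supp\gamma$.
\begin{enumerate}
\item If $q'\in\WF(T_\gamma)$, then $q'$ lies on a bulk or boundary ray containing an earlier point of $\WF(\gamma)$.
\item Suppose that $q'$ is timelike, and that its ray contains exactly one earlier point $q$ of $\WF(\gamma)$. Then $q'\in\WF(T_\gamma)$ if and only if $q\in\WFe(\gamma)$.
\end{enumerate}
\end{thm}

\begin{cor}[Bulk-cone singularities]\label{cor:cone}
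The timelike covectors in $\WF(G_y)$ are exactly the later reflection points of the bulk rays issuing from $T^*_yY$. All other points of $\WF(G_y)$ lie on the forward boundary rays issuing from $T_y^*Y$.
\end{cor}

Hubeny, Liu and Rangamani \cite{HLR} predicted, on the basis of a geodesic approximation, that boundary correlation functions are singular at points joined by a null geodesic through the bulk. See \cite{DIKLZ} for a detailed study on black holes. Corollary~\ref{cor:cone} proves this for the retarded stress tensor correlator of classical gravity. On the light cone of the boundary itself we prove only the stated inclusion, and we do not compute the orders of the singularities.

For the Klein-Gordon equation, propagation of singularities on these spaces is due to Vasy \cite{V-AdS}. Gannot and Wrochna \cite{GW} extended it to Robin conditions. Scalar two-point functions and Dirichlet-to-Neumann maps are studied in \cite{W,EUW}; see also \cite{CS} for boundaries at finite distance. For gravity, Ishibashi and Wald \cite{IW} analyzed perturbations of exact anti-de Sitter space by separating variables. Friedrich \cite{Fr}, for $n=3$, and Enciso and Kamran \cite{EK} proved existence theorems for the nonlinear equations with regular data. We know of no earlier propagation theorem for gravitational perturbations at the conformal boundary.

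Our method comes from Vasy's work on differential forms on manifolds with corners \cite{V-forms}. There one chooses a trivialization adapted to the boundary conditions rather than to the fiber metric, microlocalizes by operators which are scalar in it, and measures with an auxiliary positive inner product. The matrix terms caused by the loss of self-adjointness are absorbed by the positivity of the commutator. Here the natural frame is unsuitable, but there is a good trivialization of a larger bundle. This is the tractor bundle \cite{BEG}, or the tangent bundle of the cone over $X^\circ$. Its use for fields with spin goes back at least to Fronsdal \cite{Fro}; see also \cite{GSW}, and \cite{Ha} for asymptotically hyperbolic spaces.

Section~\ref{sec:idea} constructs the trivialization, and Section~\ref{sec:comm} the commutants. Sections~\ref{sec:ell}--\ref{sec:tgt} treat spacelike, timelike and null boundary covectors, in this order. In Section~\ref{sec:prop} we deduce propagation and solvability for the gauge-fixed operators. In Section~\ref{sec:gauge} we remove the gauge and prove the results stated above.

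\section{Setup and idea of the proof}\label{sec:idea}
We first extend the wave front set to the boundary. Define $\cA^s\subset\CI(X^\circ)$ like $\cD^s$, with boundedness in $\CI$ in place of boundedness in distributions. For $u\in\cD$ we call $q\in T^*Y\setminus o$ {\em regular} if there are an operator $A(y,D_y)$ elliptic at $q$, and numbers $\ep>0$ and $N$, such that
\[
x^NAu\in L^2((0,\ep);H^m)\quad\text{for all }m.
\]
From now on $\WF(u)$ is the union of the usual wave front set over $X^\circ$ and the set of non-regular $q$. We call all points outside it regular.

If in addition $u\in\cD^s$, then $Au\in\cA^s$ for small $x$. Indeed, interpolating between the displayed bound for large $m$ and a bound in $x^{s'}L^2(dx/x;H^{-M})$ gives bounds in $x^{s''}L^2(dx/x;H^m)$ for all $s''<s$ and all $m$. One then interpolates with the bounds on $(x\pa_x)^ju$. It follows that differential operators with coefficients in $x^{-N}\cB$ do not increase $\WF$. Moreover,
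\begin{equation}\label{eq:trace}
u-x^su_0(y)\in\cD^{s+1}\ \Longrightarrow\ \WF(u_0)\subset\WF(u),
\end{equation}
since at a regular point $x\pa_x(x^{-s}Au)\in\cA^1$, so that $x^{-s}Au$ converges in $\CI$.

The next lemma allows us to change weights. Let $L=I(x\pa_x)+xL'$ near $Y$, where $L'$ is a matrix differential operator in $x\pa_x,\pa_y$ with coefficients in $\cB$. We assume that on each summand of a smooth splitting over $Y$, $I$ is a scalar quadratic polynomial with constant coefficients and real roots.

\begin{lemma}\label{lemma:ind}
\begin{enumerate}
\item For $f\in\cD^s$ and any $N$ there is $v\in\cD^s$ with $Lv-f\in\cD^N$. If $f$ is forward or backward, $v$ can be chosen so as well. If $f$ is regular at a given $q\in T^*Y$, $v$ can be chosen regular at $q$.
\item If $u\in\cD^s$, $Lu\in\cD^{s'}$, and no root lies in $[s,s')$, then $u\in\cD^{s'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
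The equation $(x\pa_x-\sigma)v=f$ is solved in $\cD^s$ by $v=x^\sigma\int_{x_0}^xz^{-\sigma-1}f(z)\,dz$, where $x_0=0$ if $\sigma<s$ and $x_0=\ep$ otherwise. For small $\ep$ this preserves regularity at $q$. So we can solve $I(x\pa_x)v=f$, and then $Lv-f\in\cD^{s+1}$. Iteration gives (1) locally. A partition of unity, with supports on which $t$ and $\tau$ vary by at most $1$, gives it globally. Any two solutions of $I(x\pa_x)u=f$ differ by terms $x^\sigma u_0(y)$ with $\sigma$ a root, and logarithms if the root is double. Applying this repeatedly to $I(x\pa_x)u=Lu-xL'u$ gives (2).
\end{proof}

We turn to the Einstein equations. Let $\delta_g$ be minus the divergence, $\delta_g^*V=\frac12\cL_Vg$, and $\beta=\delta_g+\frac12d\tr$. The de Donder gauge is $\beta h=0$. On functions, vectors and symmetric two-tensors respectively, put
\[
L_0=\nabla^*\nabla+2n,\qquad L_1=\nabla^*\nabla+n,\qquad L_2=\nabla^*\nabla-2+2g\tr-2\mathring W,
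\]
where $W$ is the Weyl tensor and $(\mathring Wh)_{ik}=W_{ijkl}h^{jl}$. The following identities hold for Einstein metrics of any signature; see \cite[Chapters 1 and 12]{Besse}:
\begin{equation}\label{eq:ids}\begin{gathered}
\cE=L_2-2\delta_g^*\beta,\qquad 2\beta\delta_g^*=L_1,\qquad\beta L_2=L_1\beta,\\
L_2\delta_g^*=\delta_g^*L_1,\qquad L_1d=dL_0,\qquad L_2(\varphi g)=(L_0\varphi)g.
\end{gathered}\end{equation}
By transposition, $\delta_g$ and $\tr$ also intertwine the $L_j$.

Let $K=\frac12\pa_xk$, and let $\Gamma^c_{ab}$ be the Christoffel symbols of $k$. Then
\begin{equation}\label{eq:LC}\begin{aligned}
\nabla_{e_0}e_0&=0,&\nabla_{e_a}e_0&=-e_a+xK_a^be_b,\\
\nabla_{e_0}e_a&=xK_a^be_b,&\nabla_{e_a}e_b&=x\Gamma^c_{ab}e_c+(k_{ab}-xK_{ab})e_0.
\end{aligned}\end{equation}
Let $\Theta_a$ be the derivation of the tensor algebra with $\Theta_ae_0=-e_a$ and $\Theta_ae_b=(k_0)_{ab}e_0$. By \eqref{eq:LC}, the indicial polynomial of $\nabla^*\nabla$ is $s(n-s)-k_0^{ab}\Theta_a\Theta_b$. Since $W$ vanishes at $Y$, as we check below, each $L_j$ has the form required in Lemma~\ref{lemma:ind}, with $I(s)=s(n-s)+\mu$ on each summand (cf.\ \cite{GL}). The values are
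\begin{equation}\label{eq:roots}
\begin{array}{ll}
\mu=0&\text{on trace-free tangential two-tensors},\\
\mu=n+1&\text{on tangential vectors and on mixed two-tensors},\\
\mu=2n&\text{on the remaining, scalar, summands}.
\end{array}
\end{equation}
The roots are $0$ and $n$ in the first case, and lie outside $(-1,n+1)$ in the others.

The difficulty is now visible. The components of $h$ decay at different rates, and $x^{-2}L_2$ contains the term $-2x^{-1}k_0^{ab}\Theta_a\pa_{y_b}$. Since $x^{-1}$ counts as a derivative, by Hardy's inequality, this term is of principal order. For a timelike direction $\Theta_a$ generates a boost, so no positive inner product makes the term symmetric. We therefore look for a frame in which the operator takes the following form.

\begin{Def}
A second order operator $P$ on a vector bundle over $X$ is {\em asymptotically scalar} if it has the principal symbol of $\nabla^*\nabla$ and, in local trivializations at $Y$,
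\[
P=(\nabla^*\nabla+\mu)\otimes\Id+xP'.
\]
Here $\nabla^*\nabla$ acts on functions, $\mu\geq0$ is constant, and $P'$ is a matrix operator of first order in $x\pa_x,x\pa_y$ with coefficients in $\cB$.
\end{Def}

This class is closed under adjoints for the density of $g$ and any smooth Hermitian metric on the bundle. No symmetry of $P'$ is required.

Let $\cT=TX^\circ\oplus\RR Z$, with the metric $g\oplus(-1)$ and the metric connection
\[
\sD_UV=\nabla_UV+g(U,V)Z,\qquad\sD_UZ=U.
\]
We extend $\cT$ to $X$ by declaring the following to be a smooth frame:
\begin{equation}\label{eq:frame}
f_+=x^{-1}(Z+e_0),\qquad e_1,\ldots,e_n,\qquad f_-=x(Z-e_0).
\end{equation}
The metric stays non-degenerate, as the $f_\pm$ are null and $\la f_+,f_-\ra=-2$. We have $Z=\frac12(xf_++x^{-1}f_-)$ and $e_0=\frac12(xf_+-x^{-1}f_-)$. Hence the inclusion $\iota$ of $j$-tensors into $\cT^{\otimes j}$ and the orthogonal projection $\pi$ in the other direction both map $\cD^s$ to $\cD^{s-j}$, and $\WF(\iota h)=\WF(h)$.

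\begin{prop}\label{prop:frame}
The operators $P_0=L_0$, $P_1=\sD^*\sD+n+1$ on $\cT$, and $P_2=\sD^*\sD-2\mathring W$ on $S^2\cT$ are asymptotically scalar. They satisfy
\begin{equation}\label{eq:lift}\begin{split}
P_1\iota V&=\iota L_1V+2(\delta_gV)Z,\\
P_2\iota h&=\iota L_2h+2(Z\otimes\delta_gh+\delta_gh\otimes Z)-2(\tr h)(g+Z\otimes Z).
\end{split}\end{equation}
\end{prop}

\begin{proof}
From \eqref{eq:LC} we get $\sD_{\pa_x}f_\pm=0$, $\sD_{\pa_x}e_a=K_a^be_b$, and, with $\pa_a=\pa_{y_a}$,
\begin{gather*}
\sD_{\pa_a}f_+=x^{-1}K_a^be_b,\qquad\sD_{\pa_a}f_-=2e_a-xK_a^be_b,\\
\sD_{\pa_a}e_b=\Gamma_{ab}^ce_c+k_{ab}f_+-\tfrac12K_{ab}(xf_+-x^{-1}f_-).
\end{gather*}
Since $x^{-1}K\in k_2+x\cB$, all these coefficients and their first derivatives are in $\cB$. In the frame \eqref{eq:frame} we thus have $\sD_{e_i}\in e_i\otimes\Id+x\cB$, so $\sD^*\sD$ is asymptotically scalar.

The curvature $F$ of $\sD$ annihilates $Z$. On $TX^\circ$ it is the difference between the curvature of $g$ and that of constant curvature $-1$, which is $W$. The matrix of $F$ along two coordinate vector fields has entries in $\cB$. Applying it to $e_a$ and to $f_+$ shows that $W_{ijab}\in x^2\cB$ and $W_{ij0b}\in x^3\cB$. A non-zero component of $W$ has at most two indices $0$, and each costs a factor $x^{-1}$ on passing to \eqref{eq:frame}. So $\mathring W\in x\cB$ in this frame.

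Finally, $\sD_iV=\nabla_iV+V_iZ$, and $\sD_ih=\nabla_ih+Z\otimes h_i+h_i\otimes Z$ with $h_i=h(e_i,\cdot)$. Differentiating again and contracting gives
\begin{align*}
\sD^*\sD V&=\nabla^*\nabla V-V+2(\delta_gV)Z,\\
\sD^*\sD h&=\nabla^*\nabla h-2h+2(Z\otimes\delta_gh+\delta_gh\otimes Z)-2(\tr h)Z\otimes Z,
\end{align*}
which is \eqref{eq:lift}.
\end{proof}

The plan is to analyze asymptotically scalar operators by commutants acting componentwise. The extra terms in \eqref{eq:lift} solve equations of lower tensor rank, so the results pass to the $L_j$ by induction.

\section{Commutator constructions}\label{sec:comm}
We work in a boundary chart, with sections cut off to have compact support in $y$. Norms and pairings are those of $L^2(dx\,dy)$, {\em with the Euclidean inner product of the trivialization}. Let $\Psi^m$ denote the tangential matrix operators $A(x,y,D_y)$ whose symbols, with all their $x\pa_x$-derivatives, are bounded in $S^m$. We say that $w$ is $H^m$ at $(x,y,\eta)$, where $x\geq0$, if $Aw\in L^2$ for some scalar $A\in\Psi^m$ which is smooth in $x$ and elliptic at this point. For $x>0$, we say that $w$ is {\em tangentially smooth} there if one such $Aw$ is $\CI$.

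Let $P$ be asymptotically scalar, let $u\in\cD^+$, and let $q\in T^*Y\setminus o$ be regular for $Pu$. {\em These are standing hypotheses for $P$ in Sections~\ref{sec:comm}--\ref{sec:tgt}.} By Lemma~\ref{lemma:ind} we may subtract a section regular at $q$ and assume that $u\in\cD^n$. Put
\[
w=x^{(1-n)/2}u,\qquad Q=x^{-(n+3)/2}Px^{(n-1)/2},\qquad\bw=(D_xw,\ x^{-1}w,\ \la D_y\ra w).
\]
Then $w\in\cD^2$, $Qw\in\cD^0$, and
\begin{equation}\label{eq:Q}
Qw=(D_x^2+cx^{-2}-R)w+E\bw,\qquad c=\mu+\tfrac{n^2-1}4>0.
\end{equation}
Here $R\in\Psi^2$ is scalar and symmetric with principal symbol $r$, and $E\in\Psi^0$. On a fixed neighborhood of $q$, $Qw$ is $H^m$ for all $m$. All commutants are supported in this neighborhood. For some $M$, the functions $D_x^2w$, $x^{-1}D_xw$ and $x^{-2}w$ are in $L^2_xH_y^{-M}$, and $\bw\to0$ in $H^{-M}$ as $x\to0$. This starts our inductions on regularity, and shows that no boundary terms arise below.

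The commutants have the shape used in \cite{MS,V-forms}. Let $\chi_0(s)=e^{-1/s}$ for $s>0$, and $\chi_0(s)=0$ otherwise. Let $\chi_1$ be smooth, zero for $s\leq0$, positive for $s>0$, and $1$ for $s\geq1$. Given functions $\phi$ and $\chi\geq0$, homogeneous of degree zero in $\eta$, and a large constant $\digamma$, put
\[
a=\chi_0(-\phi/\digamma)\chi,\qquad b=\big(2\digamma^{-1}(\chi_0\chi_0')(-\phi/\digamma)\big)^{1/2}\chi.
\]
The common support of $a$ and $b$ does not depend on $\digamma$, and
\begin{equation}\label{eq:ab}
a^2=(2\digamma)^{-1}\phi^2b^2,\qquad d(a^2)=-b^2d\phi\quad\text{off }\supp d\chi.
\end{equation}
Let $\ell=\la\eta\ra^m(1+\kappa\la\eta\ra)^{-M'}$ with $0<\kappa\leq1$. We take $M'$ so large that, for $\kappa>0$, all the pairings and integrations by parts below are justified. Let $A$ and $B$ be the {\em scalar} operators with symbols $a\ell$ and $b\ell$, cut off near $\eta=0$. We write $O(1)$ for quantities bounded as $\kappa\to0$, with all other parameters fixed. If $\|Bv\|=O(1)$, then $v$ is $H^m$ where $a>0$.

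\begin{lemma}\label{lemma:absorb}
Let $v,v'$ be $H^{m-1/2}$ on $\supp a$. Let $N$ be a bounded family in $\Psi^{2m}$, microsupported in $\supp a$, with principal symbol $b^2\ell^2e$, where $e$ is a bounded family of matrix symbols of order zero.
\begin{enumerate}
\item If $\re e\geq c_0$, then $\re\la Nv,v\ra\geq c_0\|Bv\|^2-O(1)$.
\item If $|e|\leq c_0$, then $2|\la Nv,v'\ra|\leq c_0(\|Bv\|^2+\|Bv'\|^2)+O(1)$.
\end{enumerate}
In particular, for every $E\in\Psi^0$ there is $C$, independent of $\digamma$, such that
\begin{equation}\label{eq:absorb}
|\la Ev,A^*Av'\ra|\leq C\digamma^{-1}(\|Bv\|^2+\|Bv'\|^2)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Part (1) is the sharp G\aa rding inequality for systems \cite[Theorem 18.6.14]{Hor}, applied for each $x$. Part (2) follows by applying it to the pair $(v,v')$. Then \eqref{eq:absorb} follows from \eqref{eq:ab}.
\end{proof}

Terms in which a Hamilton vector field differentiates $\ell$ contain the factor $a^2$, so they are also $O(\digamma^{-1})$ relative to $b^2\ell^2$. We always choose $\digamma$ last.

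Over $X^\circ$ we use the standard theory for systems with real scalar principal symbol \cite[Section 26.1]{Hor}, \cite{De}. Where the right-hand side is microlocally smooth, a solution is microlocally smooth off the characteristic set, and its microlocal Sobolev or $\CI$ regularity propagates along bicharacteristics. The next lemma relates this to tangential regularity.

\begin{lemma}\label{lemma:compare}
Let $w\in\cD$ and $z=(x,y,\eta)$, with $x>0$ small and $\eta\neq0$.
\begin{enumerate}
\item If $w$ is $H^m$, or tangentially smooth, at $z$, then it is microlocally $H^m$, or smooth, at $(x,y,\xi,\eta)$ for all $\xi$.
\item Let $L$ be a differential operator with principal symbol $(\xi^2-r)\Id$, with $Lw$ tangentially smooth at $z$. Let $S=S_1D_x+S_0$ with $S_j$ tangential. If $Sw$ is microlocally smooth at $(x,y,\xi,\eta)$ for all $\xi$, then it is tangentially smooth at $z$.
\end{enumerate}
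\end{lemma}

\begin{proof}
The product of a tangential operator and an ordinary pseudodifferential operator whose symbol vanishes near $\eta=0$ is an ordinary pseudodifferential operator \cite[Theorem 18.1.35]{Hor}. This gives (1).

For (2), let $\Pi$ be an ordinary operator which is microlocally $\Id$ near $\eta=0$ and $0$ near the characteristic set. Let $A_0$ be tangential and microsupported close to $z$. Then $A_0S(\Id-\Pi)w$ is smooth, by the hypothesis near the characteristic set and by ellipticity elsewhere. Also $\Pi w=\Pi'Lw$ modulo $\CI$, with $\Pi'$ pseudodifferential. All these operators lie in the calculus of the metric $|dx|^2+|dy|^2+\la\eta\ra^{-2}(|d\xi|^2+|d\eta|^2)$, in which products with disjoint supports gain every power of $\la\eta\ra$ \cite[Section 18.5]{Hor}. So $A_0S\Pi'Lw$, and hence $A_0Sw$, lies in $H^{-M}_xH_y^m$ for one $M$ and all $m$. Interpolating with the smoothness in $x$ shows that it is $\CI$.
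\end{proof}

We also need a way to prescribe a microlocal solution at a point.

\begin{lemma}\label{lemma:switch}
Let $p$ be an interior point of a ray, with $p\notin\WF(L_jh_0)$. Let $\sigma\in\CI(X)$ vanish at $p$ and have non-zero derivative along the ray there. For small $\ep>0$ there is a distribution $f$ with compact support in $X^\circ$, and with $\WF(f)$ close to $p$ and contained in $\{\ep\leq\sigma\leq2\ep\}$, which has the following property. If $L_jh-f$ is regular on the piece $0\leq\sigma\leq3\ep$ of the ray, and $h$ is regular at the end $\sigma=3\ep$, then $h-h_0$ is regular at $p$.
\end{lemma}

\begin{proof}
Let $\theta$ be $1$ for $\sigma\leq\ep$ and $0$ for $\sigma\geq2\ep$. Put $f=\Pi L_j(\theta h_0)$, where $\Pi$ is microlocally $\Id$ on the piece and is microsupported near $p$, off $\WF(L_jh_0)$. Then apply interior propagation to $h-\theta h_0$.
\end{proof}

\section{Elliptic estimates}\label{sec:ell}

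\begin{lemma}\label{lemma:Dir}
Let $B$ be scalar with symbol $b\ell$, where $b$ is any smooth symbol of order zero supported near $q$. If $\bw$ is $H^{m-1/2}$ on $\supp b$, then
\[
\|BD_xw\|^2+c\|Bx^{-1}w\|^2=\la RBw,Bw\ra+O(1).
\]
\end{lemma}

\begin{proof}
Pair \eqref{eq:Q} with $B^*Bw$ and integrate by parts once in $x$. Note that $w$ is $H^{m+1/2}$ on $\supp b$. The terms containing $E$ or $[D_x,B^*B]$ pair $\bw$ with $w$ through an operator of order $2m$. The term containing $[B,R]$ pairs $w$ with itself through an operator of order $2m+1$. All of these are $O(1)$, as is $\la Qw,B^*Bw\ra$.
\end{proof}

\begin{prop}[Elliptic regularity]\label{prop:ell}
If $q$ is spacelike, then $q\notin\WF(u)$.
\end{prop}

\begin{proof}
On a neighborhood of $q$ we have $r\leq-c_0|\eta|^2$ with $c_0>0$. If $\bw$ is $H^{m-1/2}$ on this neighborhood, Lemma~\ref{lemma:Dir} and G\aa rding's inequality show that it is $H^m$ there. The claim follows by induction.
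\end{proof}

\section{Normal propagation}\label{sec:normal}
Let $q$ be timelike. Near $q$ the characteristic set consists of two sheets $\xi=\pm\sqrt r$, each containing one {\em half-ray} which ends at $q$. Let $\Lambda\in\Psi^1$ be scalar, symmetric, elliptic and invertible, with $\pa_x\Lambda\in\Psi^1$, and with principal symbol $\lambda$ satisfying $\lambda^2=r$ near $q$.

\begin{lemma}\label{lemma:close}
Let $L$ be as in Lemma~\ref{lemma:compare}, let $w,Lw\in\cD$, and let $q\notin\WF(Lw)$. Suppose that for some $N$, $x^Nw$ is $H^m$ for all $m$ at every point of a neighborhood $U$ of $q$ in $T^*Y$. Then $q\notin\WF(w)$.
\end{lemma}

\begin{proof}
For a smaller neighborhood $U'$ and small $\ep$, every characteristic point over $(0,\ep)\times U'$ is joined to $U$ by a bicharacteristic on which $Lw$ is regular. Interior propagation and Lemma~\ref{lemma:compare} show that $w$ is tangentially smooth on $(0,\ep)\times U'$. Thus $x^Nw$ is $H^m$ for all $m$ on $[0,\ep)\times U'$, and the claim follows by compactness.
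\end{proof}

For $q_1=(y_1,\eta_1)$ near $q$, let $\omega=|y-y_1|^2+\big|\eta/|\eta|-\eta_1/|\eta_1|\big|^2$. Define $a,b,A,B$ as functions of a {\em real} variable $z$ in place of $x$, using
\begin{equation}\label{eq:normal}
\phi=z+\omega-\delta,\qquad\chi=\chi_1(z/\delta+2).
\end{equation}
On $\supp a$ we have $-2\delta\leq z\leq\delta$ and $\omega\leq3\delta$, so $|\sH_\lambda\omega|\leq\frac14$ for small $\delta$. Here $\sH$ denotes the Hamilton vector field in $(y,\eta)$. Put $G=A^*A$ and $\dot G=\pa_zG$. A subscript $\pm$ on these operators means evaluation at $z=\pm x$. Note that $d\chi$ contributes only for the sign $-$, and only where $\delta\leq x\leq2\delta$.

\begin{prop}[Normal propagation]\label{prop:normal}
If one of the half-rays contains points outside $\WF(u)$ arbitrarily close to $q$, then $q\notin\WF(u)$.
\end{prop}

\begin{proof}
Choose the sign of $\Lambda$ so that this half-ray lies in $\xi=-\lambda$. By interior propagation, $w$ is regular on this sheet over $(0,\ep)\times U$, for some neighborhood $U$ of $q$. By Lemma~\ref{lemma:close}, it suffices to show that if $\bw$ is $H^{m-1/2}$ at $q_1\in U$, then it is $H^m$ there. Take $\delta$ so small that $\bw$ is $H^{m-1/2}$ on $\{x\leq2\delta,\ \omega\leq3\delta\}$.

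For $C_\pm,C'_\pm\in\Psi^0$, the product $(\pm D_x-\Lambda-C_\pm)(\pm D_x+\Lambda+C'_\pm)$ equals
\[
D_x^2-\Lambda^2\pm(C'_\pm-C_\pm)D_x\pm[D_x,\Lambda]-\Lambda C_\pm'-C_\pm\Lambda
\]
modulo $x^{-1}\Psi^0$. We choose $C'_\pm-C_\pm$ and $C'_\pm+C_\pm$ to match the first order terms of $Q$. Put $w_\pm=(\pm D_x+\Lambda+C'_\pm)w$ and $v=x^{-1}w$. Then
\begin{equation}\label{eq:first}
(\pm D_x-\Lambda)w_\pm+cx^{-2}w=C_\pm w_\pm+C''_\pm v+F_\pm,
\end{equation}
where $C''_\pm\in\Psi^0$, and $F_\pm$ is $H^{m'}$ near $q$ for all $m'$.

We claim that $v$ and $w_-$ are $H^m$ where $\delta\leq x\leq2\delta$ and $\omega\leq3\delta$. For $v$ this is clear. In this region the coefficients are smooth, and the same construction, continued to all orders, gives $Q=(D_x+\Lambda')(D_x-\Lambda'')$ modulo tangentially smoothing terms, with $\Lambda',\Lambda''\in\Lambda+\Psi^0$. Now $(D_x-\Lambda'')w$ is microlocally smooth where $\xi\neq-\lambda$ by ellipticity, and where $\xi=-\lambda$ by hypothesis. By Lemma~\ref{lemma:compare} it is tangentially smooth. Since $w_-+(D_x-\Lambda'')w\in\Psi^0w$, the claim follows.

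Pair \eqref{eq:first} with $G_\pm w_\pm$, take twice the imaginary part, and sum over the signs. The first term gives $\sum\la N_\pm w_\pm,w_\pm\ra$, where
\[
N_\pm=\dot G_\pm-i[\Lambda,G_\pm].
\]
For the potential term, put $J=G_+-G_-$, so that $\pa_xJ=\dot G_++\dot G_-$. Then
\begin{align*}
2\im\la x^{-2}w,G_\pm\Lambda w\ra&=-\la i[\Lambda,G_\pm]v,v\ra,\\
2\im\la x^{-2}w,JD_xw\ra&=\la(2x^{-1}J-\pa_xJ)v,v\ra.
\end{align*}
As $J$ vanishes at $x=0$, we have $x^{-1}J-\pa_xJ=xJ_1$ with $J_1$ bounded in $\Psi^{2m}$, and $\la xJ_1v,v\ra=\la J_1w,v\ra=O(1)$. So the potential contributes $c\sum\la N_\pm v,v\ra+O(1)$, together with the terms $2c\im\la v,G_\pm C'_\pm v\ra$. We estimate these terms, and those from the right side of \eqref{eq:first}, by \eqref{eq:absorb}. With $\mathcal N=\sum(\|B_\pm w_\pm\|^2+c\|B_\pm v\|^2)$, this gives
\[
-\sum\big(\la N_\pm w_\pm,w_\pm\ra+c\la N_\pm v,v\ra\big)\leq C\digamma^{-1}\mathcal N+O(1).
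\]
The principal symbol of $-N_\pm$ is $b^2\ell^2(1-\sH_\lambda\omega+O(\digamma^{-1}))$, apart from a term containing $d\chi$, which contributes $O(1)$ by the claim. By Lemma~\ref{lemma:absorb}, the left side is at least $\frac12\mathcal N-O(1)$ for large $\digamma$. Hence $\mathcal N=O(1)$. Thus $w_\pm$ and $v$, and therefore $\bw$, are $H^m$ at $q_1$.
\end{proof}

To show that singularities actually appear on $Y$, we also treat $x$ as an evolution variable. The equation then resembles a wave equation on a de Sitter-like space, cf.\ \cite{V-dS}, and no special frame is needed. In the following statement all tensors are defined near the base point of $q$, and half-rays are taken short.

\begin{prop}\label{prop:side}
For $j=1,2$ and all sufficiently large $N$, the following hold.
\begin{enumerate}
\item If $h\in\cD^N$ and $q\notin\WF(L_jh)$, then $q\notin\WF(h)$.
\item If $h\in\cD$ is regular on both half-rays and $q\notin\WF(L_jh)$, then $q\notin\WF(h)$.
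\item For $f\in\cD^N$ there is $h\in\cD^N$ with $q\notin\WF(L_jh-f)$.
\item Let $p$ lie on one half-ray, with $p\notin\WF(L_jh_0)$. There is $h\in\cD$ such that $h-h_0$ is regular at $p$, $h$ is regular on the other half-ray, and $L_jh$ is regular on the closed segment from $q$ to $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Microlocally near $q$, $x^{-2}L_j$ agrees with an operator on $(0,\ep)\times\RR^n$ of the form
\[
\tilde L=D_x^2-\Lambda^2+x^{-1}(E_0D_x+E_1)+x^{-2}E_2,\qquad E_0,E_2\in\Psi^0,\ E_1\in\Psi^1.
\]
Put $\bh=(\Lambda h+D_xh,\Lambda h-D_xh,x^{-1}h)$ and $\mathbf\Lambda=\operatorname{diag}(\Lambda,-\Lambda,0)$. Then
\begin{equation}\label{eq:side}
D_x\bh=\mathbf\Lambda\bh+x^{-1}C\bh+(\tilde Lh,-\tilde Lh,0),\qquad C\in\Psi^0.
\end{equation}

We prove (1) and (2) together, with the upper signs for (1). Let $\bu=x^{\mp\nu}\bh$, where $\nu>\sup|\sigma_0(C)|+1$ and $\bu\in\cD^2$. In (1) we can take $\nu=N-3$, and in (2) any large $\nu$. By Lemma~\ref{lemma:close}, it suffices to show that if $x^{-1/2}\bu$ is $H^{m-1/2}$ at a point $q_1$ near $q$, then it is $H^m$ there. With the commutant \eqref{eq:normal}, equation \eqref{eq:side} gives
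\[
2\nu\|x^{-1/2}A_\pm\bu\|^2\pm2\im\la x^{-1}C\bu,G_\pm\bu\ra=\la(\dot G_\pm\mp i[\mathbf\Lambda,G_\pm])\bu,\bu\ra+O(1).
\]
For large $\digamma$, the principal symbol on the right is non-positive apart from the term containing $d\chi$. That term occurs only in (2), and there $\bu$ is tangentially smooth on its support, by interior propagation and Lemma~\ref{lemma:compare}. So the right side is at most $O(1)$. By G\aa rding's inequality the left side is at least $2\|x^{-1/2}A_\pm\bu\|^2-O(1)$, which completes the step.

For $x>0$ the equation $\tilde Lh=F$ is hyperbolic with respect to $x$, so its Cauchy problem is solvable. For $F=0$, the energy estimate for \eqref{eq:side} gives
\[
\|\bh(x)\|_{H^m}\leq C_m\max(x/x',x'/x)^{\nu_0}\|\bh(x')\|_{H^m}.
\]
The exponent $\nu_0$ is independent of $m$. To see this, use the equivalent norm $\|\la\vartheta D_y\ra^m\cdot\|$, in which the norm of $C$ is at most $\|C\|_{L^2\to L^2}+O_m(\vartheta)$. For $N>\nu_0+2$, Duhamel's formula with the source $x^{-2}f$, integrated from $x=0$, converges. It gives $h$ and $x\pa_xh$ the bounds defining $\cD^N$, and the equation gives the higher derivatives. This proves (3).

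For (4), take $f$ from Lemma~\ref{lemma:switch} with $\sigma=x-x(p)$. Solve $\tilde Lh=x^{-2}f$ with $h=0$ for $x$ above the support of $f$. Then $h\in\cD$ by the energy estimate, and $L_jh-f$ is regular at $q$ and on both half-rays. Interior propagation and Lemma~\ref{lemma:switch} give the remaining assertions.
\end{proof}

\section{Tangential propagation}\label{sec:tgt}

\begin{prop}[Tangential propagation]\label{prop:tgt}
Let $q$ be null. If the boundary ray through $q$ contains points outside $\WF(u)$ arbitrarily close to $q$, then $q\notin\WF(u)$.
\end{prop}

\begin{proof}
Let $r_0=r|_{x=0}$. Choose coordinates $(\psi,\rho)$ on the cosphere bundle of $Y$, centered at $q$, with $\sH_{r_0}\psi=\pm|\eta|$ and $\sH_{r_0}\rho=0$. We choose the sign so that $(\psi,\rho)=(-\delta,0)$ is regular for arbitrarily small $\delta>0$. For $0<\ep\leq\delta$ and $0<\theta<1$, put
\[
\phi=\frac\psi\delta+\frac{x^4+|\rho|^2}{\ep^2}-\theta,\qquad\chi=\chi_1\Big(\frac{\psi+\delta}\ep+1\Big).
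\]
On $\supp a$ we have $|\psi|\leq2\delta$ and $x^2,|\rho|\leq2\ep$. Now $r_0$ vanishes on $\rho=0$, and $r-r_0$ is $x^2$ times a symbol of order two. Hence on $\supp a$
\begin{equation}\label{eq:tgt}
|r|\leq C\ep|\eta|^2,\qquad|\pa_x\phi|\leq C\ep^{-1/2},\qquad\pm|\eta|^{-1}\sH_r\phi\geq\delta^{-1}-C.
\end{equation}
In this proof $C$ is independent of $\delta,\ep,\theta,m$ and $\digamma$. Once $\delta$ is fixed, we take $\ep$ so small that $\bw$ is $H^m$ for all $m$ on $\supp a\cap\supp d\chi$, for all $\theta$. This is possible because these sets shrink to the regular point.

Suppose that $\bw$ is $H^{m-1/2}$ on $\supp a$, and let $w_1=\la D_y\ra w$. Lemma~\ref{lemma:Dir} and \eqref{eq:tgt} give
\begin{equation}\label{eq:small}
\|BD_xw\|^2+\|Bx^{-1}w\|^2\leq C\ep\|Bw_1\|^2+O(1).
\end{equation}
Let $G=A^*\la D_y\ra A$. It commutes with the scalar potential in \eqref{eq:Q}, so
\[
2\im\la Qw-E\bw,Gw\ra=2\re\la(\pa_xG)w,D_xw\ra-\la i[R,G]w,w\ra.
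\]
We express $w$ in terms of $w_1$ and apply Lemma~\ref{lemma:absorb}, \eqref{eq:ab} and \eqref{eq:tgt} to the three terms. This yields
\[
(\delta^{-1}-C)\|Bw_1\|^2\leq C\big(\ep^{-1}\|BD_xw\|^2+\|Bw_1\|^2\big)+C'\digamma^{-1}\|B\bw\|^2+O(1),
\]
with $C'$ independent of $\digamma$. Insert \eqref{eq:small}, fix $\delta$ small in terms of $C$, and take $\digamma$ large. We obtain $\|B\bw\|=O(1)$.

Let $\mathcal U$ be the union of the sets $\supp a$ over $0<\theta<1$. At each point of $\mathcal U$, either some $a$ is positive or $\bw$ is already known to be $H^m$ for all $m$. So if $\bw$ is $H^{m-1/2}$ on $\mathcal U$, it is $H^m$ on $\mathcal U$. Since $\mathcal U$ is a neighborhood of $q$ independent of $m$, the proposition follows.
\end{proof}

\section{Propagation of singularities}\label{sec:prop}

\begin{thm}\label{thm:fixed}
Let $L$ be an asymptotically scalar operator, or one of the $L_j$.
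\begin{enumerate}
\item For $u\in\cD^+$, every point of $\WF(u)\setminus\WF(Lu)$ lies on a ray. A segment of a ray disjoint from $\WF(Lu)$ is either contained in $\WF(u)$ or disjoint from it.
\item For $0<s\leq n$, $L$ is bijective on the forward elements of $\cD^s$, and on the backward ones.
\end{enumerate}
\end{thm}

Part (1) is local. It therefore also holds if $u$ is {\em admissible} at each boundary point $q$ concerned, meaning that $u$ is locally the sum of an element of $\cD^+$ and an element of $\cD$ regular at $q$.

\begin{proof}
First let $L=P$ be asymptotically scalar. The first assertion of (1) is Proposition~\ref{prop:ell} together with interior ellipticity. The regular points of the segment form an open subset by Lemma~\ref{lemma:compare}(1). They form a closed subset by Propositions~\ref{prop:normal} and \ref{prop:tgt} and interior propagation. This proves (1).

For (2) we combine this with an energy estimate, as in \cite{V-AdS}. Let $\hat g=x^2g$, and fix a smooth Hermitian metric and a compatible connection $\hat\nabla$ on the bundle. Define $Q$ and $w$ globally as in Section~\ref{sec:comm}, and now let $\bw=(\hat\nabla w,x^{-1}w)$. Then $Qw=\hat\nabla^*\hat\nabla w+cx^{-2}w+O(|\bw|)$. Put
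\[
\mathsf T=\re(\hat\nabla w\otimes\overline{\hat\nabla w})-\tfrac12\hat g\big(\hat g^{-1}(\hat\nabla w,\overline{\hat\nabla w})+cx^{-2}|w|^2\big).
\]
Let $U$ be a smooth timelike vector field, tangent to $Y$, in the same half-cone as the gradient $\hat\nabla\tau$. As $c>0$, $\mathsf T(U,\hat\nabla\tau)$ is comparable to $|\bw|^2$ on compact sets. As $Ux=O(x)$, the divergence of $\mathsf T(U,\cdot)$ is $O(|\bw|^2+|Qw|^2)$. Let $w\in\cA^2$ vanish for $t<t_0$, and integrate the divergence of $e^{-\digamma\tau}\mathsf T(U,\cdot)$ over $\Omega=\{t\geq t_0,\tau\leq\tau_0\}$. The flux through $Y$ vanishes, and the flux through $\tau=\tau_0$ is non-negative. For large $\digamma$ we get
\begin{equation}\label{eq:energy}
\|\bw\|_{L^2(\Omega)}\leq C\|Qw\|_{L^2(\Omega)}.
\end{equation}

Suppose that $u\in\cD^+$ is forward and that $Pu\in\cA^s$, both on $\{\tau<\tau_0\}$. Tracing rays backward, (1) and Lemma~\ref{lemma:ind} show that $u\in\cA^s$ there. If $Pu=0$, then $u\in\cA^n$, and $u=0$ by \eqref{eq:energy}. This proves uniqueness. The substitution $(t,\tau)\mapsto(-\tau,-t)$ gives the corresponding backward statements on $\{t>t_0\}$.

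For existence, note that in the variable $\log x$ the operator $P$ is $-(x\pa_x)^2$ plus terms of order at most one in $x\pa_x$ and two in $\pa_y$, with coefficients in $\cB$. We may therefore trade two derivatives in $y$ for one in $\log x$, repeatedly. Thus, if $x^{-s}u$ lies in some Sobolev space in $(\log x,y)$ and $Pu\in\cD^{s'}$ with $s'>s$, then $u\in\cD^s$.

Fix $n/2<\sigma<n$. Let $\varphi\in\cA^\sigma$ be supported in $\{\tau\leq\tau_0\}$, and put $F=x^{-(n+3)/2}\varphi$. Then $xF\in L^2(\Omega)$, so \eqref{eq:energy} gives $|\la w,F\ra|\leq C\|Qw\|_{L^2(\Omega)}$ for test sections $w$ in $X^\circ\cap\{t>t_0\}$. By the Hahn-Banach theorem there is $w^*\in L^2(\Omega)$ such that $v=x^{(n-1)/2}w^*$ solves $P^*v=\varphi$ in $\{t>t_0\}$. By the last two paragraphs, $v\in\cD^{n/2-1}$, hence $v\in\cA^\sigma$, and the solutions for different $t_0$ agree. So $P^*$ is bijective on the Fr\'echet space of sections in $\cA^\sigma$ supported in $\{\tau\leq\tau_0\}$. Its inverse $S$ is continuous by the open mapping theorem.

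Now let $f\in\cD^s$ be forward. By Lemma~\ref{lemma:ind} we may assume that $f\in\cD^n$. For compactly supported $\varphi\in\cA^\sigma$ define $\la u,\varphi\ra=\la f,S\varphi\ra$, using the density of $g$. The supports of $f$ and $S\varphi$ meet in a compact set, so this is a continuous functional. We have $Pu=f$, and $u$ is forward by backward uniqueness for $P^*$. By continuity, $x^{\sigma-n}u$ lies locally in a Sobolev space in $(\log x,y)$. Hence $u\in\cD^{n-\sigma}$, and $u\in\cD^n$ by Lemma~\ref{lemma:ind}. The backward problem is symmetric, so (2) holds for $P$.

We treat the $L_j$ by induction on $j$, the case $j=0$ being included above. For (1), we work near one point. By Lemma~\ref{lemma:ind} and \eqref{eq:roots} we may assume that $u\in\cD^n$, so that $\iota u\in\cD^{n-2}\subset\cD^+$. The tensors $\delta_gu$ and, if $j=2$, $\tr u$ solve equations of lower rank, with right-hand sides $\delta_gL_ju$ and $\tr L_ju$. If $u$ is regular at one point of the segment, so are these tensors, and by induction they are regular on the whole segment. By \eqref{eq:lift} so is $P_j\iota u$, and the result for $P_j$ applies. Points not on rays are treated in the same way.

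If $u\in\cD^+$ is forward and $L_ju=0$, then $u\in\cD^n$. Its divergence and trace vanish by induction. So $P_j\iota u=0$, and $u=0$.

For existence we may assume that $f\in\cD^{n+2}$. Let $\tilde u\in\cD^n$ be the forward solution of $P_j\tilde u=\iota f$. The operators $P_j$ and $L_j$ are formally symmetric for the indefinite fiber metrics. Transposing \eqref{eq:lift} therefore gives
\[
f=L_1\pi\tilde u+d\varphi\quad(j=1),\qquad f=L_2\pi\tilde u+\delta_g^*V+\varphi g\quad(j=2).
\]
Here $V$ and $\varphi$ are contractions of $\tilde u$ with at most two of the vectors $Z,e_i$. Like $\pi\tilde u$, they are forward and lie in $\cD^{n-2}$. By induction we can solve $L_0\varphi'=\varphi$ and, if $j=2$, $L_1V'=V$. By \eqref{eq:ids}, the tensor $u=\pi\tilde u+d\varphi'$, respectively $u=\pi\tilde u+\delta_g^*V'+\varphi'g$, solves $L_ju=f$. It lies in $\cD^{n-2}$, hence in $\cD^n$.
\end{proof}

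\section{Gauge invariance and the stress tensor}\label{sec:gauge}

\begin{proof}[Proof of Proposition~\ref{prop:forward}]
Let $h_0$ be $x^{-2}\gamma$, cut off to a thin collar. Since $\gamma$ is trace-free, \eqref{eq:roots} and \eqref{eq:LC} give $L_2h_0\in\cD^1$ and $\beta h_0\in\cD^1$. By Theorem~\ref{thm:fixed} there is a forward $h_\gamma\in h_0+\cD^1$ with $L_2h_\gamma=0$. Then $\beta h_\gamma\in\cD^1$ is forward and is annihilated by $L_1$, so it vanishes. By \eqref{eq:ids}, $h_\gamma$ is a solution.

If $h\in\cD^+$ is a forward solution, let $V\in\cD^+$ be the forward solution of $L_1V=2\beta h$. Then $h-\delta_g^*V$ is annihilated by $\beta$ and $\cE$, hence by $L_2$, so it vanishes. This proves (1).

The same construction, with $\beta h$ multiplied by a cutoff, puts any solution in de Donder gauge near a compact set on which it is in $\cD^+$. There $L_2h=0$, so $h\in\cD^n$ and $I(x\pa_x)h\in\cD^{n+1}$. The only root in $[n,n+1)$ is $n$, and it belongs to the trace-free tangential tensors. This gives the expansion in (2). A gauge change $V\in\cD^+$ preserving the de Donder gauge satisfies $L_1V=0$, so $V\in\cD^{n+1}$ by \eqref{eq:roots}, and $T$ is unchanged.
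\end{proof}

\begin{lemma}\label{lemma:gauge}
Let $h$ be a solution in de Donder gauge near a compact segment of a bulk ray, admissible at its reflection points. Suppose that one interior point $p$ of the segment is outside $\WFe(h)$. Then all are, and $T(h)$ is regular at each reflection point near which $h\in\cD^+$.
\end{lemma}

\begin{proof}
Let $h-\delta_g^*V_0$ be regular at $p$. Applying $\beta$ shows that $L_1V_0$ is regular at $p$. Take $f$ from Lemma~\ref{lemma:switch} for $V_0$ and $\sigma=t-t(p)$, and let $V\in\cD^n$ be the backward solution of $L_1V=f$. As $f$ vanishes near $Y$, we have $V\in\cD^{n+1}$. By Theorem~\ref{thm:fixed}(1), $V$ is regular on the maximal ray for $\sigma>2\ep$, because this ray leaves $\supp V$. Hence $V-V_0$, and so $h-\delta_g^*V$, is regular at $p$.

Now $L_2(h-\delta_g^*V)=-\delta_g^*f$ is regular where $\sigma\leq0$. Therefore $h-\delta_g^*V$ is regular on the part of the segment before $p$. By \eqref{eq:trace} this gives both assertions for that part. For the later part, reverse time.
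\end{proof}

It remains to compare essential singularities on the half-rays with the boundary data. For $V=V^0x\pa_x+V^a\pa_a$, with tangential part $V'$, the components of $\cL_Vg$ are
\begin{equation}\label{eq:Lie}\begin{gathered}
(\cL_Vg)_{00}=2x\pa_xV^0,\qquad(\cL_Vg)_{0a}=k_{ab}\pa_xV^b+x\pa_aV^0,\\
(\cL_Vg)_{ab}=(\cL_{V'}k-2V^0k+V^0x\pa_xk)_{ab}.
\end{gathered}\end{equation}
Thus the normal components of any tensor can be removed by two integrations in $x$.

\begin{lemma}[Detection]\label{lemma:detect}
Let $q$ be timelike, and let $h\in\cD^+$ be a solution near its base point. If $q\notin\WF(T(h))$, then both half-rays are disjoint from $\WFe(h)$ near $q$.
\end{lemma}

\begin{proof}
We may assume that $h$ is in de Donder gauge, so that its normal components are in $\cD^{n+1}$. Removing them by integrating \eqref{eq:Lie} from $x=0$ changes $h$ by an element of $\cD^{n+1}$. We obtain a tangential solution $x^{-2}\dot k$ with $\dot k-x^nT\in\cD^{n+1}$.

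For metrics $x^{-2}(dx^2+k)$, the Einstein equations include
\[
x\pa_x(x\pa_x-n)k-(\tr_kx\pa_xk)k=2x^2\Ric(k)+\mathcal Q_1,\qquad\tr_k\big(x\pa_x(x\pa_x-2)k\big)=\mathcal Q_2,
\]
where the $\mathcal Q_i$ are quadratic in $x\pa_xk$; see \cite{FG,HSS}. We linearize, and take the trace-free part of the first equation together with the second. Since $x\pa_xk\in x^2\cB$, this gives an equation $L\dot k=0$ as in Lemma~\ref{lemma:ind}, whose roots are $0$, $2$ and $n$.

The tensor $L(\dot k-x^nT)=-L(x^nT)$ lies in $\cD^{n+1}$ and is regular at $q$. By Lemma~\ref{lemma:ind}(1) it equals $Lv$ modulo $\cD^N$, with $v\in\cD^{n+1}$ regular at $q$. By Lemma~\ref{lemma:ind}(2), $\dot k-x^nT-v\in\cD^N$. Thus $x^{-2}\dot k=h'+h''$, where $h'$ is regular at $q$, $h''\in\cD^N$, and $N$ is as large as we wish.

By Proposition~\ref{prop:side}(3) there is $V\in\cD^N$ such that $L_1V-2\beta h''$ is regular at $q$. Put $\tilde h=h''-\delta_g^*V\in\cD^N$. Both $\beta\tilde h$ and $\cE\tilde h=-\cE h'$ are regular at $q$, hence so is $L_2\tilde h$. By Proposition~\ref{prop:side}(1), $\tilde h$ is regular at $q$. So $h$ is pure gauge modulo a tensor regular at $q$, and Lemma~\ref{lemma:compare}(1) finishes the proof.
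\end{proof}

\begin{lemma}[Emission]\label{lemma:emit}
Let $q$ be timelike. Suppose that near $q$ one half-ray is disjoint from $\WF(h_\gamma)$ and the other from $\WFe(h_\gamma)$. Then $q\notin\WFe(\gamma)$.
\end{lemma}

\begin{proof}
Let $h_\gamma-\cL_{V_0}g$ be regular at a point $p$ of the second half-ray. Then $L_1V_0$ is regular at $p$. Let $V\in\cD$ be given by Proposition~\ref{prop:side}(4). By \eqref{eq:ids} and interior propagation, $h'=h_\gamma-\cL_Vg$ satisfies the hypotheses of Proposition~\ref{prop:side}(2). So it is regular at $q$.

We remove the normal components of $h'$ by integrating \eqref{eq:Lie} from a small $x=\ep$. This changes $V$ by a field regular at $q$, so $h'$ stays regular. Now the normal components of $\cL_Vg$ equal those of $h_\gamma$, which lie in $\cD^1$. By \eqref{eq:Lie}, $V^0=\varphi$ and $V^a=v^a$ modulo $\cD^1$, for distributions $\varphi,v$ on $Y$. Hence
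\[
h'_{ab}-(\gamma-\cL_vk_0+2\varphi k_0)_{ab}\in\cD^1,
\]
and the conclusion follows from \eqref{eq:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
Put $h$ in de Donder gauge near a compact segment of $\Gamma$. This changes neither $\WFe(h)$ nor $T(h)$. If a reflection point is outside $\WF(T(h))$, Lemma~\ref{lemma:detect} provides an interior point outside $\WFe(h)$. If there is such an interior point, Lemma~\ref{lemma:gauge} shows that the segment avoids both sets. As the segment is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
We have $L_2h_\gamma=0$, and $h_\gamma$ is admissible at every boundary point outside $\WF(\gamma)$. If $q'\in\WF(T_\gamma)$, then $q'\in\WF(h_\gamma)$ by \eqref{eq:trace}. By Theorem~\ref{thm:fixed}(1), $q'$ lies on a ray, and this ray, traced backward, stays in $\WF(h_\gamma)$ until it meets $\WF(\gamma)$. It must do so, since $h_\gamma$ is forward. This proves (1).

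In (2), the same argument shows that $h_\gamma$ is regular on the half-ray arriving at $q$. Suppose that $q'\notin\WF(T_\gamma)$. By Lemmas~\ref{lemma:detect} and \ref{lemma:gauge}, the half-ray leaving $q$ is disjoint from $\WFe(h_\gamma)$. So $q\notin\WFe(\gamma)$ by Lemma~\ref{lemma:emit}.

Conversely, let $q\notin\WFe(\gamma)$. There is then a trace-free $\gamma_1=\cL_vk_0-2\varphi k_0$ such that $\gamma-\gamma_1$ is regular at $q$. We may take $v$ and $\varphi$ to be supported so close to the base point of $q$ that they vanish near all other reflection points of the ray. Let $V$ be $\varphi x\pa_x+v$, cut off in $x$. By \eqref{eq:Lie}, $\cL_Vg$ is a forward solution with boundary value $\gamma_1$. So $T_{\gamma_1}=0$ near $q'$ by Proposition~\ref{prop:forward}. Applying (1) to $\gamma-\gamma_1$ gives $q'\notin\WF(T_\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
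The inclusion of $\WF(G_y)$ in the stated set is Theorem~\ref{thm:cone}(1). Conversely, let $q=(y,\eta)$ be timelike. Since $t$ is strictly monotone along the ray of $q$, the ray passes over $y$ only once. As $n\geq3$, there is a smooth trace-free tensor field $\mathbf e$ whose restriction to $\ker\eta\subset T_yY$ is not a multiple of $k_0$. The map
\[
(\psi,v,\varphi)\mapsto\psi\mathbf e-i(\eta\otimes v+v\otimes\eta)-\varphi k_0
\]
is then injective, as one sees by first restricting to $\ker\eta$. It is the principal symbol at $q$ of $(\psi,v,\varphi)\mapsto\psi\mathbf e-\cL_vk_0-\varphi k_0$, with the order of $v$ shifted by one. By microlocal ellipticity, $q\notin\WFe(\psi\mathbf e)$ implies $q\notin\WF(\psi)$. Taking $\psi$ to be the delta distribution at $y$, we get $q\in\WFe(\psi\mathbf e)$. By Theorem~\ref{thm:cone}(2), every later reflection point of the ray of $q$ lies in $\WF(G_y)$.
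\end{proof}

\begin{thebibliography}{99}
\bibitem{BEG} T.~N. Bailey, M.~G. Eastwood and A.~R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. 24 (1994).
\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{CS} A.~P. Contini and A.~Strohmaier, \emph{Hadamard states for spacetimes with timelike boundaries}, arXiv:2609.13358.
\bibitem{HSS} S.~de Haro, K.~Skenderis and S.~N. Solodukhin, \emph{Holographic reconstruction of spacetime and renormalization in the AdS/CFT correspondence}, Comm. Math. Phys. 217 (2001).
\bibitem{De} N.~Dencker, \emph{On the propagation of polarization sets for systems of real principal type}, J. Funct. Anal. 46 (1982).
\bibitem{DIKLZ} M.~Dodelson, C.~Iossa, R.~Karlsson, A.~Lupsasca and A.~Zhiboedov, \emph{Black hole bulk-cone singularities}, J. High Energy Phys. (2024).
\bibitem{EK} A.~Enciso and N.~Kamran, \emph{Lorentzian Einstein metrics with prescribed conformal infinity}, J. Differential Geom. 112 (2019).
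\bibitem{EUW} A.~Enciso, G.~Uhlmann and M.~Wrochna, \emph{The Dirichlet-to-Neumann map on asymptotically anti-de Sitter spaces and holography}, preprint.
\bibitem{FG} C.~Fefferman and C.~R. Graham, \emph{The ambient metric}, Princeton University Press, 2012.
\bibitem{Fr} H.~Friedrich, \emph{Einstein equations and conformal structure: existence of anti-de Sitter-type space-times}, J. Geom. Phys. 17 (1995).
\bibitem{Fro} C.~Fronsdal, \emph{Singletons and massless, integral-spin fields on de Sitter space}, Phys. Rev. D 20 (1979).
\bibitem{GW} O.~Gannot and M.~Wrochna, \emph{Propagation of singularities on AdS spacetimes for general boundary conditions and the holographic Hadamard condition}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{GSW} A.~R. Gover, A.~Shaukat and A.~Waldron, \emph{Tractors, mass and Weyl invariance}, Nuclear Phys. B 812 (2009).
\bibitem{GL} C.~R. Graham and J.~M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
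\bibitem{Ha} C.~Hadfield, \emph{Resonances for symmetric tensors on asymptotically hyperbolic spaces}, Anal. PDE 10 (2017).
\bibitem{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer, 1985.
\bibitem{HLR} V.~E. Hubeny, H.~Liu and M.~Rangamani, \emph{Bulk-cone singularities \& signatures of horizon formation in AdS/CFT}, J. High Energy Phys. 01 (2007), 009.
\bibitem{IW} A.~Ishibashi and R.~M. Wald, \emph{Dynamics in non-globally-hyperbolic static spacetimes III: anti-de Sitter spacetime}, Classical Quantum Gravity 21 (2004).
\bibitem{MS} R.~B. Melrose and J.~Sj\"ostrand, \emph{Singularities of boundary value problems I}, Comm. Pure Appl. Math. 31 (1978).
\bibitem{V-forms} A.~Vasy, \emph{Diffraction at corners for the wave equation on differential forms}, Comm. Partial Differential Equations 35 (2010); arXiv:0906.0738.
\bibitem{V-dS} A.~Vasy, \emph{The wave equation on asymptotically de Sitter-like spaces}, Adv. Math. 223 (2010).
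\bibitem{V-AdS} A.~Vasy, \emph{The wave equation on asymptotically anti de Sitter spaces}, Anal. PDE 5 (2012).
\bibitem{W} M.~Wrochna, \emph{The holographic Hadamard condition on asymptotically anti-de Sitter spacetimes}, Lett. Math. Phys. 107 (2017).
\end{thebibliography}

\end{document}
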